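\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{indentfirst}

\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\def\prf{{\it Proof.\ }}
\def\ctd{\hfill$\Box$\medskip}
\def\ov{\overline}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}

\title{The character of the free special Jordan algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which elements of a free associative algebra of characteristic zero are Jordan polynomials, and how many there are. First we show that a symmetric element is a Jordan polynomial if and only if it has order at most one after a generic substitution of Clifford type. Then we deduce a closed formula for the character of the free special Jordan algebra, valid for any number of generators and in all degrees. For at most three generators this reduces to Cohn's theorem of 1954. We also describe all elements that eat tetrads.
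\end{abstract}

\section{Definitions, examples, and results}

The ground field $F$ has characteristic zero. Let $X$ be a vector space with a finite or countable basis $x_1,x_2,\ldots$, and let $A$ be the free associative algebra with 1 on this basis. The smallest subspace $J\subset A$ that contains $X$ and is closed under the product
$$
a\cdot b=\tfrac12(ab+ba)
$$
is the {\em free special Jordan algebra}. Its elements are called {\em Jordan elements}. Let $*$ be the involution of $A$ that fixes $X$, and let $H$ be the space of symmetric elements without constant term. Then $J\subseteq H$. We denote by $A_k$ the span of the associative products of at most $k$ Jordan elements.

A {\em Poisson superalgebra} is an associative supercommutative superalgebra with a Lie superbracket $\{\,,\}$ that satisfies the Leibniz rule. The free Poisson superalgebra on a superspace $W$ is the supersymmetric algebra $\Sym(\Lie W)$ of the free Lie superalgebra $\Lie W$.

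\smallskip
{\bf Example 1.} In a Clifford algebra $Cl(W)$ the subspace $F+W$ is closed under $a\cdot b$. The {\em tetrad} $x_1x_2x_3x_4+x_4x_3x_2x_1\in H$ takes the value $2w_1w_2w_3w_4$ on an orthonormal system. Hence it is not a Jordan element.

\smallskip
{\bf Example 2.} Here is a generic version of ``a scalar plus a vector''. Let $T$ be the free associative superalgebra on even generators $f_i$ and odd generators $v_i$. To a supercommutator in $m$ letters $f$ and $m'$ letters $v$ we assign the {\em order} $2-2m-m'$. Thus $v_i$ has order 1, the elements $f_i$ and $v_iv_j+v_jv_i$ have order 0, and all other supercommutators have negative order. Let $T_k$ be the span of the products of supercommutators whose orders add up to at most $k$. By the Poincar\'e--Birkhoff--Witt theorem,
$$
P=\gr T=\bigoplus_{k\in\mathbf Z}P^k
$$
is the free Poisson superalgebra on the $f_i,v_i$. Its bracket has degree $-2$, and $P^k$ has the parity of $k$. We define a homomorphism
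$$
\iota:A\rightarrow T,\qquad \iota(x_i)=f_i+v_i.
$$

{\bf Example 3.} The space $P^0\oplus P^1$ carries the product
\begin{equation}\label{kantor}
(\alpha+u)\cdot(\beta+w)=\bigl(\alpha\beta+\tfrac12\{u,w\}\bigr)+(\alpha w+\beta u).
\end{equation}
Up to a rescaling of the bracket, this is a subalgebra of the even part of the Kantor double of $P$, see \cite{Kan}. There is a homomorphism $J\to P^0\oplus P^1$ that sends $x_i$ to $f_i+v_i$ (Lemma \ref{symbol}). We write it as $a\mapsto\chi(a)+\lambda(a)$.

\smallskip
Lie elements of $A$ are recognized by the criteria of Friedrichs and Dynkin--Specht--Wever, and are counted by Witt's formula \cite{Reu}. The corresponding problem for Jordan elements goes back to P.\,M.\,Cohn \cite{Cohn}. He proved that $H$ is generated as a Jordan algebra by $X$ and the tetrads in the generators, so that $J=H$ for $\dim X\leq3$.

For more generators the problem was studied by D.\,Robbins \cite{Rob}. I.\,Kashuba and O.\,Mathieu \cite{KM} computed $H/J$ in low degrees and conjectured a character formula for the free Jordan algebra. V.\,Dotsenko and I.\,Hentzel \cite{DH} computed that algebra up to degree 10 and disproved the conjecture. Recently F.\,Mashurov and B.\,Sartayev \cite{MS} gave a polynomial criterion for Jordan elements. We know of no earlier formula for the dimensions of $J$ in all degrees, for any $\dim X\geq4$.

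An element $a\in J$ {\em eats tetrads} if $abcd+dcba\in J$ for all $b,c,d\in J$. The existence of nonzero ideals of such elements is the basis of the structure theory of prime Jordan algebras \cite{Zel,McZ}.

Our method comes from the work of I.\,Shestakov and E.\,Zelmanov \cite{SZ} on simple Jordan superalgebras with an even part of Clifford type. They grade a superalgebra by reflections, so that each homogeneous element imitates a Clifford monomial. Then they prove relations by bringing in vectors that the given elements do not involve. We apply both steps to the free algebra. The splitting $x_i=f_i+v_i$ is the eigenspace decomposition for a generic reflection, and the order of an element is the length of the Clifford monomial that it imitates. The unused vectors become unused factors of a product of Jordan elements. Two such factors are needed to define a bracket, and two more to prove that it is well defined. This is why the argument works for products of length $k\geq4$. No result of \cite{SZ} is used.

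Several ingredients are known from elsewhere. The splitting $x=f+v$ is familiar from Cuntz's algebra $A*A$ \cite{Cu}. The passage from filtered algebras to Kantor doubles is due to Shestakov \cite{Sh}. The space $\Omega^2$ below appears in \cite{AG,KM}. Lemma \ref{reg} is a standard regularity argument, cf.\ \cite{EHU}.

For $\dim X=n<\infty$ we write $\ch$ for the multigraded Hilbert series in $t_1,\ldots,t_n$, that is, the $GL_n$-character. Put
$$
p_j=t_1^j+\cdots+t_n^j,\qquad M_j(z)=\frac1j\sum_{d|j}\mu(j/d)z^d,
$$
where $\mu$ is the M\"obius function. Define power series $G_k$ in the $t_i$ by the following expansion in descending powers of $q$:
\begin{equation}\label{G}
\frac1{1-q^{-1}}\prod_{j\geq1}\Bigl(1+\frac{p_j}{q^j+1+q^{-j}}\Bigr)^{-M_j(q^2)}=\sum_k(-1)^kG_k\,q^k .
\end{equation}
{\bf Theorem 1.} {\em An element $h\in H$ is a Jordan element if and only if $\iota(h)\in T_1$. Moreover, $\iota^{-1}(T_k)=A_k$ for all $k\geq3$.}\\[2mm]
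{\bf Theorem 2.} {\em Let $\dim X=n$. Then $\ch(A_k/A_{k-1})=G_k$ for $k\geq4$, and
$$
\ch J=\frac12\Bigl(\frac1{1-p_1}+\frac{1+p_1}{1-p_2}\Bigr)-1-\sum_{i\geq1}(G_{4i}+G_{4i+1}).
$$
Each $G_k$ is a polynomial divided by $\prod_i(1-t_i)\prod_{i\leq j}(1-t_it_j)$, and $G_k=0$ for $k>n$. For $n\geq2$ the space of multilinear Jordan elements of degree $n$ has dimension
$$
\frac{n!}2-\sum_{\substack{4\leq k\leq n\\ k\equiv0,1\ (\mathrm{mod}\ 4)}}[u^{n-k}]\,
\frac{(1+u^2)(1+2u^2)\cdots(1+(n-1)u^2)}{(1+u)(1-u+u^2)^n},
$$
where $[u^m]$ denotes the coefficient of $u^m$.}\\[2mm]
{\bf Theorem 3.} {\em Let $X$ be infinite dimensional. An element $a\in J$ eats tetrads if and only if $\lambda(a)=0$. The largest ideal of such elements is the kernel of the homomorphism $J\to P^0\oplus P^1$.}

\medskip
For instance, on four generators
$$
\ch(H/J)=\frac{t_1t_2t_3t_4}{\prod_i(1-t_i)\prod_{i\leq j}(1-t_it_j)}.
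$$
The table compares our multilinear dimensions with those of the free Jordan algebra computed in \cite{DH}.
$$
\begin{array}{l|rrrrrrr}
n&4&5&6&7&8&9&10\\ \hline
\text{Theorem 2}&11&55&330&2345&19047&174015&1761695\\
\text{free Jordan}&11&55&330&2345&19089&175203&1785840
\end{array}
$$
The rows agree below degree 8, where there are no special identities. In degree 8 they differ by 42, the dimension of the irreducible $S_8$-module of shape $(3,3,2)$, which is the multidegree of Glennie's identity \cite{Gl}. These data are not used in the proofs. We do not determine the second row in general.

\section{Proof of Theorem 1}

Setting generators equal to zero preserves the filtrations $A_k$ and $T_k$, so we may assume that $\dim X<\infty$. Let $\Lambda$ be the exterior algebra of the vector space $J$, and let $\bar a\in\Lambda^1$ be the copy of $a\in J$. Let $\Omega=\bigoplus_k\Omega^k$ be the quotient of $\Lambda$ by the relations $\bar a\,\ov{a^2}=0$, or equivalently by
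\begin{equation}\label{R1}
\bar a\,\ov{b\cdot c}+\bar b\,\ov{c\cdot a}+\bar c\,\ov{a\cdot b}=0.
\end{equation}
Let $E$ be the exterior algebra of $X$. Its generators act on $\Omega$ as the $\bar x_i$ and on $P$ as the $v_i$. The word ``degree'' refers to the grading by $k$. The usual degree in the $x_i$ is called the $X$-degree.

\begin{lem}\label{omega}
The algebra $\Omega$ maps onto $\gr A=\bigoplus_kA_k/A_{k-1}$. The involution acts on $A_k/A_{k-1}$ as $(-1)^{k(k-1)/2}$. For $k\geq1$ we have $\Omega^k=E^{k-1}\Omega^1$.
\end{lem}
\prf
For $a\in J$ the associative products $aa$ and $aa^2$ lie in $J$. This gives the first two assertions. By \eqref{R1},
\begin{equation}\label{move}
\ov{a\cdot b}\;\bar c=\bar a\,\ov{b\cdot c}+\bar b\,\ov{a\cdot c}.
\end{equation}
Induction on the $X$-degree of the first factor gives $\Omega^2=E^1\Omega^1$, and the last assertion follows.
\ctd

For $a,b,c\in J$ put
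$$
D_{a,b}\,c=2\bigl(a\cdot(b\cdot c)-b\cdot(a\cdot c)\bigr)=\tfrac12[[a,b],c].
$$
These elements span the same space as the associators of $J$. Let $\Pi$ be the Poisson superalgebra with odd generators $\bar a$, depending linearly on $a\in J$, and with defining relations \eqref{R1} and
\begin{equation}\label{R2}
\ov{D_{a,b}\,c}=\{\bar a\bar b,\bar c\}=\bar a\{\bar b,\bar c\}-\bar b\{\bar a,\bar c\}.
\end{equation}
It is graded, with generators of degree 1 and a bracket of degree $-2$.

\begin{lem}\label{symbol}
We have $\iota(A_k)\subseteq T_k$ for $k\geq0$, and the homomorphism $\chi+\lambda$ of Example 3 exists. There is a Poisson homomorphism $\Pi\to P$, $\bar a\mapsto\lambda(a)$. The composites $\Omega\to\Pi\to P$ and $\Omega\to\gr A\to P$ coincide.
\end{lem}
\prf
An element of $T_1$ is a sum $a_0+a_1$ of an even element of $T_0$ and an odd element of $T_1$. For two such sums $a_1b_1+b_1a_1$ is a supercommutator, so it lies in $T_0$. Hence $T_1$ is closed under the Jordan product. Therefore $\iota(J)\subseteq T_1$ and $\iota(A_k)\subseteq T_k$.

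For $\iota(a)=a_0+a_1$ let $\chi(a)\in P^0$ and $\lambda(a)\in P^1$ be the classes of $a_0$ and $a_1$. Taking the even and odd parts of a Jordan product, we get
\begin{equation}\label{chi}
\begin{aligned}
\chi(a\cdot b)&=\chi(a)\chi(b)+\tfrac12\{\lambda(a),\lambda(b)\},\\
\lambda(a\cdot b)&=\chi(a)\lambda(b)+\chi(b)\lambda(a).
\end{aligned}
\end{equation}
This is the product \eqref{kantor}. It follows that $\lambda(a)\lambda(a^2)=0$, and that $\lambda(a\cdot(b\cdot c))$ is the sum of $\frac12\lambda(a)\{\lambda(b),\lambda(c)\}$ and an expression symmetric in $a,b,c$. So \eqref{R1} and \eqref{R2} hold in $P$. Both composites send $\bar a$ to $\lambda(a)$.
\ctd

We will prove that for $k\geq4$ the map $\Omega^k\to\Pi^k$ is bijective and the map $\Pi^k\to P^k$ is injective.

\begin{lem}\label{Did}
The operator $D_{a,b}$ is a derivation of $J$. We have $D_{a,a^2}=0$ and $D_{a,b}c+D_{b,c}a+D_{c,a}b=0$. For every $u\in J$ the element
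$$
\bar a\,\bar b\,\ov{D_{c,d}u}+\bar c\,\bar d\,\ov{D_{a,b}u}\in\Omega^3
$$
is alternating in $a,b,c,d$.
\end{lem}
\prf
The first three assertions are clear from $D_{a,b}=\frac12\,\mathrm{ad}[a,b]$. By \eqref{move} we have $\bar a\,\ov{a\cdot u}=\frac12\ov{a^2}\,\bar u$. Applying this twice, we get
$$
\bar a\,\bar b\;\ov{b\cdot(a\cdot u)}=\tfrac14\,\ov{a^2}\;\ov{b^2}\,\bar u=\bar a\,\bar b\;\ov{a\cdot(b\cdot u)}.
$$
Thus $\bar a\,\bar b\,\ov{D_{a,b}u}=0$. Linearization in $b$ shows that the element in the statement vanishes for $c=a$. It is also skew in $a,b$ and in $c,d$.
\ctd

In Lemmas \ref{onto}--\ref{into} the letters $x,y,z,w,u$ denote elements of $V=\Lambda^1$, and {\em we suppress signs}. Formulas are written as if $V$ were even, and the true formulas are recovered by the usual rule of signs. A formula with a repeated variable stands for its complete linearization. Equivalently, we compute in Grassmann envelopes.

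Let $\mathcal R\subset\Lambda^2$ be the span of the relations \eqref{R1}. Lemma \ref{Did} provides a linear map $\omega\mapsto D_\omega$ from $\Lambda^2$ to the derivations of $\Omega$ of degree 0. It vanishes on $\mathcal R$ and has the following properties:
\begin{itemize}
\item[(a)] $[D_\omega,D_{\omega'}]=D_{D_\omega\omega'}$;
\item[(b)] $D_{xy}z+D_{yz}x+D_{zx}y=0$;
\item[(c)] $xy\,D_{zw}u+zw\,D_{xy}u\in\Omega^3$ is symmetric in $x,y,z,w$.
\end{itemize}

\begin{lem}\label{onto}
The map $\Omega^k\to\Pi^k$ is surjective for $k\geq2$.
\end{lem}
\prf
Let $L_r\subset\Pi$ be the span of the Lie monomials of length $r$ in $V$. By \eqref{R2} the operator $\{xy,-\}$ maps $L_1$ into itself, hence it preserves every $L_r$. The Leibniz rule gives
$$
2zw\{x,\ell\}=z\{xw,\ell\}+w\{xz,\ell\}-x\{zw,\ell\}.
$$
So $V^2L_{r+1}\subseteq VL_r$, and by induction $V^rL_r\subseteq V^2$. Consider a product of degree $k\geq2$ of Lie monomials. If it has a factor of length $r\geq2$, then it has at least $r$ factors of length one. Thus the long factors can be removed one after another.
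\ctd

To prove injectivity we have to make brackets act on $\Omega$. We do this in an algebra of fractions.

Put $N^i=\Omega^i$ for $i\geq4$. For $i<4$ let $N^i$ be the space of $\Lambda$-linear maps $\Lambda^{\geq4-i}\to\Omega^{\geq4}$ of degree $i$. Then $N=\bigoplus_iN^i$ is a graded $\Lambda$-module. Namely, for $\varphi\in N^i$, $i<4$, and $\eta\in\Lambda^j$, the product $\eta\varphi$ is $\varphi(\eta)$ if $i+j\geq4$, and is the map $\eta'\mapsto\varphi(\eta\eta')$ otherwise. There is a natural map $\Omega\to N$, and we denote the image of the unit by 1. By construction,
\begin{equation}\label{sat}
\varphi\in N^i,\quad i<4,\quad V\varphi=0\qquad\Longrightarrow\qquad\varphi=0.
\end{equation}
We call $\varphi\in N^i$ a {\em fraction} if $i\leq0$ and $\Lambda^{2-i}\varphi\subseteq\Lambda^2\,1$.

\begin{lem}\label{Q}
There is a graded commutative algebra $Q$, which is a $\Lambda$-submodule of $N$ with unit $1$, and is generated by the image of $V$ and all fractions. We have $Q^k=\Lambda^k\,1$ for $k\geq2$ and $Q^k=\Omega^k$ for $k\geq4$.
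\end{lem}
\prf
Let $\varphi$ be a fraction of degree $i$. For $\rho\in\mathcal R$ and $\eta\in\Lambda^{\geq2-i}$ we have $\rho\eta\varphi\in\rho\Lambda^{\geq2}\,1=0$. So $\varphi$ induces a map $\Omega^{\geq4-i}\to\Omega^{\geq4}$. We extend it to a $\Lambda$-linear operator $\hat\varphi$ on $N$. For $\psi\in N^j$, $j<4-i$, we let $\hat\varphi\psi$ be the map $\eta\mapsto\varphi(\eta\psi)$ on $\Lambda^{\geq4-i-j}$. This makes sense because $\eta\psi\in N^{\geq4-i}=\Omega^{\geq4-i}$. Clearly $\hat\varphi1=\varphi$.

Let $\varphi'$ be another fraction, of degree $i'$. Take $\eta\in\Lambda^{2-i}$ and $\eta'\in\Lambda^{2-i'}$. Write $\eta\varphi=\omega1$ and $\eta'\varphi'=\omega'1$ with $\omega,\omega'\in\Lambda^2$. Then
$$
\hat\varphi\hat\varphi'(\eta\eta'1)=\omega\omega'1=\hat\varphi'\hat\varphi(\eta\eta'1).
$$
So the two operators commute on $\Omega^{\geq4-i-i'}$, and by \eqref{sat} they commute on $N$.

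Hence $V$ and the $\hat\varphi$ generate a commutative algebra of operators. Let $Q$ be its quotient by the annihilator of 1, identified with the submodule generated by 1. In a monomial of degree $k\geq2$ the fractions can be absorbed one at a time, by the definition of a fraction.
\ctd

\begin{lem}\label{der}
Every derivation $\partial:\Omega\to Q$ of degree $e\leq0$ extends uniquely to a derivation of $Q$ of degree $e$.
\end{lem}
\prf
Let $\alpha\in Q^i$. If $i+e\geq4$, then $\alpha\in\Omega^i$ and $\partial\alpha$ is given. Otherwise an extension must satisfy
\begin{equation}\label{leib}
\eta\,\partial\alpha=\partial(\eta\alpha)-\alpha\,\partial\eta
\end{equation}
for $\eta\in\Lambda^{\geq4-i-e}$. Here $\eta\alpha\in\Omega^{\geq4}$, so the right hand side is known. It is $\Lambda$-linear in $\eta$, and therefore it defines an element $\partial\alpha\in N^{i+e}$. This proves uniqueness and gives a map $\partial:Q\to N$ that agrees with the given one on $\Omega$.

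Formula \eqref{leib} holds for all $\eta$. Indeed, it holds when both sides have degree at least 4. In the other cases we multiply by a further element of $\Lambda$ to reach degree 4 and use \eqref{sat}.

If $\varphi$ is a fraction of degree $i$ and $\eta\in\Lambda^{2-i-e}$, then $\eta\varphi\in\Lambda\,1$, and \eqref{leib} gives $\eta\,\partial\varphi\in Q^2$. So $\partial\varphi$ is a fraction.

We claim that $\partial(\varphi\alpha)=\hat\varphi\,\partial\alpha+\alpha\,\partial\varphi$. By \eqref{leib} this is true for $\alpha\in\Lambda\,1$, and the difference of the two sides is $\Lambda$-linear in $\alpha$. If this difference has degree at least 4, then $\alpha\in\Lambda\,1$. Otherwise we multiply it into degree 4 and use \eqref{sat}. This proves the claim. Induction on the number of fractions in a monomial now shows that $\partial Q\subseteq Q$ and that $\partial$ is a derivation.
\ctd

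\begin{lem}\label{into}
The map $\Omega^k\to\Pi^k$ is injective for $k\geq4$.
\end{lem}
\prf
1) {\em The bracket of two generators.} For fixed $x,y$ put
$$
\theta(z,w)=zD_{xw}y+wD_{xz}y-xD_{zw}y\in\Omega^2.
$$
By (c),
$$
u\,\theta(z,w)-z\,\theta(u,w)=(uwD_{xz}+xzD_{uw})y-(uxD_{zw}+zwD_{ux})y=0.
$$
So $\theta$ extends to a $\Lambda$-linear map $\Lambda^{\geq2}\to\Omega$. We obtain a fraction $(x,y)\in Q^0$ such that
\begin{equation}\label{br}
2zw\,(x,y)=zD_{xw}y+wD_{xz}y-xD_{zw}y.
\end{equation}
Add to \eqref{br} the same equality with $x$ and $z$ interchanged, and cancel $w$ by \eqref{sat}. This gives
\begin{equation}\label{Dbr}
D_{xz}y=x(z,y)+z(x,y).
\end{equation}

Put $\sigma(y,z)=(y,z)+(z,y)$. By (b) and \eqref{Dbr},
$$
x\,\sigma(y,z)+y\,\sigma(z,x)+z\,\sigma(x,y)=0.
$$
From this we get successively $x\,\sigma(x,x)=0$, $x^2\sigma(x,y)=0$ and $x^3\sigma(y,z)=0$. Thus $\Lambda^3\sigma(y,z)=0$, and by \eqref{sat} the bracket $(y,z)$ is skew.

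\smallskip
2) {\em The bracket on $Q^{\leq2}$.} The derivation $\Lambda\to Q$ given by $y\mapsto(x,y)$ sends $yz$ to $-D_{yz}x$. So it kills $\mathcal R$, and by Lemma \ref{der} it extends to a derivation $\partial_x$ of $Q$. The derivations $D_\omega$ extend as well. By \eqref{Dbr} and uniqueness,
$$
D_{xz}=x\partial_z+z\partial_x\quad\text{on }Q.
$$

Let $\alpha\in Q^i$, $i\leq2$. The derivation $\Lambda\to Q$ given by $y\mapsto-\partial_y\alpha$ has degree $i-2\leq0$. It sends $\rho\in\mathcal R$ to $-D_\rho\alpha=0$. So it extends to a derivation $\delta_\alpha$ of $Q$. By uniqueness,
$$
\delta_x=\partial_x,\qquad\delta_{x\alpha}=x\delta_\alpha+\alpha\delta_x\ \ (i\leq1),\qquad\delta_{xz}=D_{xz}.
$$
Define $\{\alpha,\beta\}=\delta_\alpha\beta$ for $\alpha,\beta\in Q^{\leq2}$.

Let $B(\alpha,\beta)=\{\alpha,\beta\}+\{\beta,\alpha\}$. Then $B(\alpha,y)=0$, and $B(\alpha,y\beta)=yB(\alpha,\beta)$ whenever $\deg\beta\leq1$. Since $Q^2=\Lambda^2\,1$, we have $B(\alpha,\beta)=0$ for $\deg\beta=2$. Descending induction on $\deg\beta$ and \eqref{sat} show that $B=0$.

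\smallskip
3) {\em The Jacobi identity.} The expression
$$
\mathcal J(\alpha,\beta,\gamma)=\bigl([\delta_\alpha,\delta_\beta]-\delta_{\{\alpha,\beta\}}\bigr)\gamma
$$
is alternating on $Q^{\leq2}$, and it is a derivation of degree $\leq0$ in $\gamma$. By uniqueness it suffices to prove that it vanishes when all three arguments lie in $V$.

Apply $D_\omega$ to \eqref{br} and use (a) and \eqref{sat}. We get
$$
D_\omega(x,y)=(D_\omega x,y)+(x,D_\omega y),
$$
that is, $\mathcal J(x,y,\omega)=0$. For $\omega=zw$ this reads $z\mathcal J(x,y,w)+w\mathcal J(x,y,z)=0$. So $uz\,\mathcal J(x,y,w)$ is symmetric in $u,z$ and skew in $z,w$, hence it is zero. By \eqref{sat}, $\mathcal J(x,y,w)=0$.

\smallskip
4) We now have a Lie homomorphism $\Lie V\to Q^{\leq2}$. It extends to a homomorphism of commutative algebras $\Sym(\Lie V)\to Q$ that carries $\{x,-\}$ to $\partial_x$. The kernel is an ideal stable under all $\{x,-\}$, so it is a Poisson ideal. It contains the relations \eqref{R1}, and by \eqref{Dbr} it contains the relations \eqref{R2}. Thus we obtain a map $\Pi\to Q$. For $k\geq4$ the composite $\Omega^k\to\Pi^k\to Q^k=\Omega^k$ is the identity.
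\ctd

From here on, signs are written again. We turn to the map $\Pi\to P$.

Let $X_f$ and $X_v$ be the spans of the $f_i$ and of the $v_i$, and put $S^a=\Sym^aX_f$. We regard $F[f]\otimes E\subset P$ as the algebra of polynomial differential forms, with $df_i=v_i$. The Koszul complex
\begin{equation}\label{koszul}
\cdots\xrightarrow{d}E\otimes S^2\xrightarrow{d}E\otimes S^1\xrightarrow{d}E
\end{equation}
is a free resolution of the $E$-module $F$. For $a\geq1$ let $K_a=E\,dS^a$. This module is generated in degree 1 by a copy of $S^a$, with defining relations
\begin{equation}\label{Krel}
\sum_iv_i\otimes\partial m/\partial f_i,\qquad m\in S^{a+1}.
\end{equation}
The sum $Z=\bigoplus_{a\geq1}K_a$ is the space of closed forms of positive degree. Put $K=K_2$. Let $C$ be the complex of free $E$-modules
$$
E\otimes X_f\longrightarrow E\otimes F\gamma,\qquad f_i\mapsto v_i\gamma,
$$
placed in cohomological degrees 0 and 1, where $\gamma$ is a symbol of degree $-1$. The inclusion $K\subset E\otimes X_f$ gives a map $K\to C$. Tensor products of $E$-modules are taken over $E$.

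\begin{lem}\label{reg}
The map $Z\otimes K^{\otimes g}\to Z\otimes C^{\otimes g}$ is a quasi-isomorphism in degrees $\geq g+2$. In particular, in these degrees $Z\otimes K^{\otimes g}$ embeds in $Z\otimes_FX_f^{\otimes g}$.
\end{lem}
\prf
Call a graded $E$-module $Y$ {\em $m$-regular} if for every $i$ the space $\Tor_i^E(Y,F)$ is concentrated in degrees $\leq m+i$. By \eqref{koszul}, the module $Z$ is 1-regular, and every module concentrated in degrees $\leq m$ is $m$-regular. An extension of $m$-regular modules is $m$-regular. A submodule of an $m$-regular module with an $(m-1)$-regular quotient is $m$-regular.

Let $Y$ be $m$-regular. Consider the complex
\begin{equation}\label{three}
0\to Y\otimes K\to Y\otimes_FX_f\to Y\gamma\to0.
\end{equation}
By \eqref{koszul}, its three homology groups in degree $d$ are the components of degree $d+1$ of $\Tor_2^E(Y,F)$, $\Tor_1^E(Y,F)$ and $\Tor_0^E(Y,F)$. So they are concentrated in degrees at most $m+1$, $m$ and $m-1$ respectively. In particular, \eqref{three} is exact in degrees $\geq m+2$.

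The module $Y\gamma$ is $(m-1)$-regular. By the rules above, the image of $Y\otimes_FX_f\to Y\gamma$ is $m$-regular, and the kernel of this map is $(m+1)$-regular. Then the image of $Y\otimes K$ is $(m+1)$-regular, and so is $Y\otimes K$ itself.

By induction, $Y=Z\otimes K^{\otimes(g-1)}$ is $g$-regular. So $Y\otimes K\to Y\otimes C$ is a quasi-isomorphism in degrees $\geq g+2$. The terms of $C$ are free with generators of degree $\leq0$. Hence, by the induction hypothesis, $Y\otimes C\to Z\otimes C^{\otimes g}$ is also a quasi-isomorphism in these degrees.
\ctd

Let $\mathfrak b$ be the ideal of $\Pi$ generated by all brackets. Setting $x_i\mapsto f_i$ gives a homomorphism $a\mapsto a(f)$ of $J$ onto the polynomials without constant term.

\begin{lem}\label{coef}
There is an $E$-linear surjection $Z^{\geq2}\to(\Pi/\mathfrak b)^{\geq2}$ that sends $\eta\,d(a(f))$ to $\eta\,\bar a$ for $\eta\in E^{\geq1}$ and $a\in J$.
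\end{lem}
\prf
We compute in $\Pi/\mathfrak b$. Let $I\subset J$ be the span of the associators. Then $\bar a=0$ for $a\in I$, by \eqref{R2}. Since $(a\cdot b)\cdot c\in a\cdot(b\cdot c)+I$, the ideal generated by $I$ is $I+J\cdot I$. This ideal is the kernel of $a\mapsto a(f)$.

Consider $\theta=\bar u\;\ov{w\cdot D_{a,b}c}$ for $u,w,a,b,c\in J$. It is skew in $a,b$, and its cyclic sum over $a,b,c$ is zero. It is skew in $w,c$, because $D_{a,b}$ is a derivation and $D_{a,b}(w\cdot c)\in I$. As for a curvature tensor, these three properties imply that $\theta$ is symmetric under the interchange of the pairs $(w,c)$ and $(a,b)$. By \eqref{R1} it is also skew in $u,w$. Hence $\theta$ is alternating in all five variables, and the cyclic identity gives $\theta=0$.

Therefore $\bar a\bar b$ depends only on $m=a(f)$ and $m'=b(f)$. Denote it by $\langle m,m'\rangle$. By \eqref{move} and induction on the degree of $m$,
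$$
\langle m,m'\rangle=\sum_i\langle f_i,\ m'\,\partial m/\partial f_i\rangle .
$$
Adding the same formula for $\langle m',m\rangle$, we get $\sum_i\langle f_i,\partial(mm')/\partial f_i\rangle=0$. These are the relations \eqref{Krel}, so the map is well defined. It is surjective by Lemma \ref{omega}.
\ctd

The space $\Pi^k$ is spanned by {\em monomials} $\omega\,\ell_1\cdots\ell_m$. Here $\omega\in\Lambda^j$, and the $\ell_i$ are Lie monomials of length $\geq2$ in {\em letters} $\bar a$, where $a$ is a Jordan monomial. The {\em type} of such a monomial is the triple $\tau=(s,r,e)$, where $s$ is the number of brackets, $r$ is the number of letters in $\ell_1,\ldots,\ell_m$, and $e$ is the total $X$-degree of these letters. Since $r\leq2s$, we have
\begin{equation}\label{spare}
j=k+2s-r\geq k.
\end{equation}

One type is {\em later} than another if it has a larger $s$, or the same $s$ and a larger $r$, or the same $s,r$ and a smaller $e$. In each $X$-degree there are finitely many types. The sign $\equiv$ denotes equality modulo monomials of later types.

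\begin{lem}\label{letters}
Let $k\geq4$. A monomial in $\Pi^k$ with a letter of $X$-degree $\geq3$ is $\equiv0$. Moreover, let $\ell(-)$ be the product $\ell_1\cdots\ell_m$ with the place of one letter left open. Then for $x,y,z\in X$ and $\omega'\in\Lambda$,
\begin{equation}\label{cyc}
\omega'\bigl(\bar x\,\ell(\ov{y\cdot z})+\bar y\,\ell(\ov{z\cdot x})+\bar z\,\ell(\ov{x\cdot y})\bigr)\equiv0.
\end{equation}
\end{lem}
\prf
By the Leibniz rule, $\ell(\bar a\bar b)$ equals $\pm\bigl(\bar a\,\ell(\bar b)-\bar b\,\ell(\bar a)\bigr)$ plus terms with the same number of brackets and one more letter. The sign depends only on $\ell$. Applying $\ell$ to \eqref{R1}, we see that modulo such terms
\begin{equation}\label{dR}
\sum_{\text{cyclic}}\bar a\,\ell(\ov{b\cdot c})=\sum_{\text{cyclic}}\ov{b\cdot c}\;\ell(\bar a).
\end{equation}
For $a,b,c\in X$ the right hand side has a smaller $e$. This proves \eqref{cyc}.

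By \eqref{R2}, an associator in the place of a letter produces an additional bracket. So a letter may be changed by an element of $I$. By \eqref{spare} and Lemma \ref{omega} we may assume that $\omega=\omega'\bar x$ with $x\in X$.

A Jordan monomial of $X$-degree $\geq4$ is congruent modulo $I$ to a product $b\cdot c$ in which both factors have $X$-degree $\geq2$. Take $a=x$ in \eqref{dR}. All terms other than $\bar x\,\ell(\ov{b\cdot c})$ have a smaller $e$, so $\omega'\bar x\,\ell(\ov{b\cdot c})\equiv0$.

For $y,z,w\in X$ the class of $\omega'\bar x\,\ell(\ov{y\cdot(z\cdot w)})$ is symmetric in $y,z,w$. By \eqref{dR} with $(a,b,c)=(x,y,z\cdot w)$, it is skew in $x,y$. Hence it is zero.
\ctd

Let $\mathcal L_{s,r}$ be the span of the multilinear products, in $r$ variables, of Lie monomials of length $\geq2$ with $s$ brackets in total. For $\tau=(s,r,r+g)$, $0\leq g\leq r$, and $j$ as in \eqref{spare}, put
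$$
M^k_\tau=\Bigl(\mathcal L_{s,r}\otimes_F(Z\otimes K^{\otimes g})^{j+g}\otimes_FX_v^{\otimes(r-g)}\Bigr)_{S_g\times S_{r-g}} .
$$
The subscript denotes coinvariants, and permutations act with the rule of signs.

\begin{lem}\label{main}
For $k\geq4$ the map $\Pi^k\to P^k$ is injective, and $\ch\Pi^k=\sum_\tau\ch M_\tau^k$.
\end{lem}
\prf
Filter $\Pi^k$ by types, and let $\Pi^k_\tau$ be the factor of type $\tau$. By Lemma \ref{letters} and descending induction, each term of the filtration is spanned by monomials of the corresponding types whose letters are $\bar x$ or $\ov{x\cdot y}$, with $x,y\in X$.

Let $\tau=(s,r,r+g)$, so that $g$ letters have the form $\ov{x\cdot y}$. The class of a monomial in $\Pi_\tau^k$ depends only on $\omega$ modulo $\mathfrak b$. By Lemma \ref{coef} we get a surjection
$$
\mathcal L_{s,r}\otimes_FZ^j\otimes_F(S^2)^{\otimes g}\otimes_FX_v^{\otimes(r-g)}\longrightarrow\Pi^k_\tau .
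$$
By \eqref{cyc} it kills the relations \eqref{Krel} of each copy of $K$. So it induces a surjection $M_\tau^k\to\Pi_\tau^k$.

The space $P$ is spanned by products of a differential form and Lie monomials of length $\geq2$ in the $f_i,v_i$. We define their types in the same way, except that a letter $v_i$ contributes 1 to $e$ and a letter $f_i$ contributes 2. Then $P^k$ is the direct sum of its components of different types, and the component of type $\tau$ is
$$
P_\tau^k=\Bigl(\mathcal L_{s,r}\otimes_F(F[f]\otimes E^{j+g})\otimes_FX_f^{\otimes g}\otimes_FX_v^{\otimes(r-g)}\Bigr)_{S_g\times S_{r-g}}.
$$

By \eqref{chi}, $\lambda(a)$ equals $d(a(f))$ modulo brackets, and
$$
\lambda(x_i)=v_i,\qquad\lambda(x_i\cdot x_l)=f_iv_l+f_lv_i.
$$
Substitute these letters in a monomial of type $\tau$ and expand by the Leibniz rule. We get the terms in which, for each product $f_iv_l$, the factor $f_i$ stays inside the brackets and $v_l$ comes out. These have type $\tau$, and all other terms have later types.

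So $\Pi^k\to P^k$ respects the filtrations, and the composite $M_\tau^k\to\Pi_\tau^k\to P_\tau^k$ is induced by the map $Z\otimes K^{\otimes g}\to Z\otimes_FX_f^{\otimes g}$. By \eqref{spare} we have $j+g\geq g+2$. By Lemma \ref{reg} and the exactness of coinvariants, the composite is injective. Hence $M_\tau^k\cong\Pi_\tau^k$, and $\Pi_\tau^k\to P_\tau^k$ is injective for every $\tau$.
\ctd

{\bf\underline{Proof of Theorem 1.}}\\[2mm]
Let $k\geq4$. By Lemmas \ref{onto}, \ref{into} and \ref{main}, the map $\Omega^k\to P^k$ is injective. It factors through the surjection $\Omega^k\to A_k/A_{k-1}$. Therefore
\begin{equation}\label{iso}
\Pi^k\cong\Omega^k\cong A_k/A_{k-1}\hookrightarrow P^k,\qquad k\geq4.
\end{equation}
Thus an element of $A_k\setminus A_{k-1}$, $k\geq4$, is not mapped into $T_{k-1}$. This proves that $\iota^{-1}(T_k)=A_k$ for $k\geq3$.

We know that $\iota(J)\subseteq T_1$. Conversely, let $h\in H$ and $\iota(h)\in T_1$. Then $h\in A_3$. The involution acts as $-1$ on $A_3/A_2$ and on $A_2/A_1$, so $h\in A_1=F+J$. Since $h$ has no constant term, it lies in $J$.
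\ctd

\section{Proof of Theorem 2}

Let $W=X_f\oplus X_v\oplus F\gamma$, where the summands have degrees $0,1,-1$. We take $X_v$ odd, and $X_f$ and $\gamma$ even. Thus the parity is the sum of the degree and the cohomological degree. We grade $\Sym(\Lie W)$ so that the bracket has degree $-2$. Let $\mathcal G$ be its supercharacter, in which $q$ records the degree and odd elements are counted with the sign $-1$.

\begin{lem}\label{euler}
For $k\geq4$ the coefficient of $q^k$ in $\mathcal G$ is $(-1)^k\ch(A_k/A_{k-1})$.
\end{lem}
\prf
By \eqref{iso} and Lemma \ref{main}, $\ch(A_k/A_{k-1})=\sum_\tau\ch M_\tau^k$. The quasi-isomorphism of Lemma \ref{reg} commutes with $S_g$. So in $M^k_\tau$ we may replace $K$ by $C$ and take the Euler characteristic. The sum over all $\tau$ is then the Euler characteristic of the component of degree $k$ of
$$
Z\otimes_F\Sym(\Lie^{\geq2}W),
$$
where $\Lie^{\geq2}W$ is spanned by the Lie monomials of length $\geq2$.

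The second factor is concentrated in degrees $\leq0$, so only the spaces $Z^j$ with $j\geq k$ occur. By the Poincar\'e lemma,
$$
\ch Z^j=\sum_{i\geq0}(-1)^i\ch(F[f]\otimes E^{j+i}),\qquad j\geq1.
$$
This is the Euler characteristic of the component of degree $j$ of $\Sym W$. Hence we may replace $Z$ by $\Sym W$, which gives $\Sym(\Lie W)$. In degree $k$ the supercharacter is $(-1)^k$ times the Euler characteristic.
\ctd

\begin{lem}\label{prod}
The series $\mathcal G$ is equal to the left hand side of \eqref{G}.
\end{lem}
\prf
Put
$$
w_j=p_j(q^{-2j}-q^{-j})+q^{-3j}.
$$
Then $w_1$ is $q^{-2}$ times the supercharacter of $W$, and $w_j$ is obtained from $w_1$ by raising all variables to the power $j$. By Witt's formula \cite{Reu}, which holds for supercharacters by the Poincar\'e--Birkhoff--Witt theorem, the supercharacter of $\Lie W$ is
$$
-q^2\sum_{d\geq1}\frac{\mu(d)}d\log(1-w_d).
$$
Passing to the supersymmetric algebra, we get
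$$
\log\mathcal G=-\sum_{m,d\geq1}\frac{\mu(d)\,q^{2m}}{md}\log(1-w_{md})=-\sum_{j\geq1}M_j(q^2)\log(1-w_j).
$$
Now
$$
1-w_j=(1-q^{-3j})\Bigl(1+\frac{p_j}{q^j+1+q^{-j}}\Bigr).
$$
The product $\prod_j(1-q^{-3j})^{-M_j(q^2)}$ is the value of $\mathcal G$ for $X=0$. In that case $\Lie W=F\gamma$, so the product equals $1/(1-q^{-1})$.
\ctd

{\bf\underline{Proof of Theorem 2.}}\\[2mm]
By the two lemmas, $\ch(A_k/A_{k-1})=G_k$ for $k\geq4$. By Lemma \ref{omega}, the involution acts trivially on $A_k/A_{k-1}$ for $k\equiv0,1\pmod4$, and as $-1$ otherwise. Hence
$$
\ch H=\ch J+\sum_{i\geq1}(G_{4i}+G_{4i+1}).
$$
The generating series of all words is $1/(1-p_1)$, and that of palindromes is $(1+p_1)/(1-p_2)$. Their half-sum is $1+\ch H$. This gives the formula for $\ch J$.

The superalgebra $\Lie W$ is finite dimensional in each degree. Its part of positive degree is $X_v$, and its part of degree 0 is $X_f\oplus\{X_v,X_v\}$. Therefore
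$$
\mathcal G=\frac{\prod_i(1-t_iq)}{\prod_i(1-t_i)\prod_{i\leq j}(1-t_it_j)}\,\bigl(1+c_1q^{-1}+c_2q^{-2}+\cdots\bigr),
$$
where the $c_m$ are polynomials in the $t_i$. This proves the assertions on the form of $G_k$. It also gives the formula for four generators stated in Section 1.

To find the coefficient of $t_1\cdots t_n$ we put $p_j=0$ for $j\geq2$ and take $n!$ times the coefficient of $p_1^n$. After the substitution $q=-1/u$, the left hand side of \eqref{G} gives
$$
u^{-n}\,\frac{(1+u^2)(1+2u^2)\cdots(1+(n-1)u^2)}{(1+u)(1-u+u^2)^n},
$$
while the right hand side of \eqref{G} becomes $\sum_kG_ku^{-k}$. For $n\geq2$ the multilinear component of $H$ has dimension $n!/2$, and the last formula of the theorem follows.
\ctd

\section{Proof of Theorem 3}

For $a,b,c,d\in J$ the element $abcd+dcba$ lies in $H\cap A_4$. We saw that $H\cap A_3=J$. So this element lies in $J$ if and only if its class in $A_4/A_3$ is zero. By \eqref{iso} this happens if and only if
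$$
\lambda(a)\lambda(b)\lambda(c)\lambda(d)=0.
$$
Thus $a$ eats tetrads if $\lambda(a)=0$. If $\lambda(a)\neq0$, take for $b,c,d$ distinct generators $x_i,x_j,x_l$ that do not occur in $a$. Then the product is $\lambda(a)v_iv_jv_l\neq0$.

In particular, the kernel of $\chi+\lambda$ is an ideal of elements that eat tetrads. Let $a$ belong to any ideal of such elements, and let $x_i$ not occur in $a$. Then $\lambda(a)=0$, and by \eqref{chi}
$$
0=\lambda(a\cdot x_i)=\chi(a)v_i.
$$
Hence $\chi(a)=0$, and $a$ lies in this kernel.
\ctd

\end{document}
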